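\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\bM}{\mathbf M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\title[The two-term Weyl law of transmission eigenvalues]{The two-term Weyl law of transmission eigenvalues for almost every medium}
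\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the analogue of Weyl's conjecture for the transmission eigenvalue problem without complementing conditions, for almost every smooth medium. The counting function of all the eigenvalues, real or not, is the sum of a volume term, an explicit boundary term, and a remainder of lower order. This holds for every constant index on almost every smooth domain in dimension $d\ge2$, and on every smooth domain for almost every pair of smooth coefficients in dimension $d\ge 3$. The proof uses concentration of measure instead of billiard dynamics. The lack of selfadjointness is overcome by an almost sure quasi-polynomial bound on the resolvent close to the spectrum.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Transmission eigenvalues are the frequencies at which an inhomogeneous medium can be invisible, exactly or approximately, to some incident wave. They form the spectrum of a non-selfadjoint problem, and they are used to recover information on the medium from scattering data. Surveys can be found in \cite{CCH,CV}.

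The problem is as follows. Let $\Omega\subset\R^d$, $d\ge2$, be a bounded $C^\infty$ domain with boundary $\Gamma$ and outer unit normal $\nu$. Let $A$ be a real symmetric positive definite matrix function and let $\Sigma_1,\Sigma_2$ be positive functions, all in $C^\infty(\bar\Omega)$. We suppose that
\begin{equation}\label{sign}
\Sigma_1>\Sigma_2 \text{ on }\Gamma\qquad\text{or}\qquad \Sigma_1<\Sigma_2\text{ on }\Gamma .
\end{equation}
One looks for the $\lambda\in\C$ for which
\begin{equation}\label{ITE}
\begin{cases}
\dive(A\nabla u_\ell)+\lambda\Sigma_\ell u_\ell=0&\text{in }\Omega,\quad \ell=1,2,\\
u_1=u_2,\quad A\nabla u_1\cdot\nu=A\nabla u_2\cdot\nu&\text{on }\Gamma
\end{cases}
\end{equation}
has a non-trivial solution. The two equations have the same principal part, so the complementing conditions fail. Scattering by an index of refraction $n$ corresponds to $(A,\Sigma_1,\Sigma_2)=(I,n,1)$. Following \cite{FN}, where $\lambda$ has the opposite sign, we use the unknowns $w=u_1-u_2\in H^2_0(\Omega)$ and $v=\lambda u_2\in L^2(\Omega)$. They solve
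\begin{equation}\label{pencil}
\begin{cases}
\dive(A\nabla w)+\lambda\Sigma_1w+(\Sigma_1-\Sigma_2)v=\Sigma_1f,\\
\dive(A\nabla v)+\lambda\Sigma_2v=\Sigma_2g
\end{cases}
\end{equation}
with $f=g=0$. Let $T(\lambda):(f,g)\mapsto(w,v)$ be the solution operator in $[L^2(\Omega)]^2$, let $(\lambda_j)$ be the eigenvalues of \eqref{pencil} repeated according to their algebraic multiplicity, and let
\[
\cN(t)=\#\{j:|\lambda_j|\le t\}.
\]

The leading behavior of $\cN$ is well understood. With $\omega_d$ the volume of the unit ball of $\R^d$, one has $\cN(t)\sim c_0t^{d/2}$, where
\[
c_0=\frac{\omega_d}{(2\pi)^d}\int_\Omega\frac{\Sigma_1^{d/2}+\Sigma_2^{d/2}}{\sqrt{\det A}}\,dx .
\]
This is due to Robbiano \cite{Rob} for $A=I$, and to Fornerod and Nguyen \cite{FN} for anisotropic $A$ of class $C^2$. See \cite{NN} for the case where the complementing conditions hold and \cite{PS} for the ball. For smooth isotropic media, the work of Petkov and Vodev \cite{PV} combined with the eigenvalue-free regions of Vodev \cite{V18} gives the remainder $O(t^{(d-1)/2+\eps})$. We know of no result that identifies a second term.

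For the Dirichlet Laplacian, the existence of a second term is Weyl's conjecture. Ivrii \cite{Iv} proved it when the periodic billiard trajectories have measure zero. For \eqref{ITE} there is an obstacle of a different nature. Trace formulas control only sums of \emph{holomorphic} functions of the eigenvalues, and such sums do not detect the collapse of a uniformly filled disc of eigenvalues to its center. The numbers $\sqrt{\lambda_j}$ are only known to lie within a bounded distance of the real axis \cite{V18}, and moving them by a bounded distance can change $\cN(t)$ by as much as the second term.

Our purpose is to establish the two-term law for almost every medium. Fix $\psi\in C_c^\infty(\R^d)$ with $\psi\ge0$ and $\sum_{a\in\mathbb Z^d}\psi(\cdot-a)=1$. For $\kappa>0$, define two random smooth functions by
\begin{equation}\label{series}
q_i(x)=\kappa\sum_{j\ge1}2^{-j^2}\sum_{a\in\mathbb Z^d}\zeta_{i,j,a}\,\psi(2^jx-a),\qquad i=0,1,
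\end{equation}
where the $\zeta_{i,j,a}$ are independent and uniformly distributed in $[-1,1]$. Set
\begin{multline*}
c_1=-\frac{\omega_{d-1}}{(2\pi)^{d-1}}\int_\Gamma\bigg(\frac{\Sigma_1^{\frac{d-1}2}+\Sigma_2^{\frac{d-1}2}}4\\
+\frac1\pi\int_0^{\pi/2}\big(\Sigma_1\cos^2\alpha+\Sigma_2\sin^2\alpha\big)^{\frac{d-1}2}d\alpha\bigg)\sqrt{\frac{A\nu\cdot\nu}{\det A}}\,dS .
\end{multline*}
We say that a medium \emph{satisfies the two-term law} if, for some $c>0$,
\begin{equation}\label{law}
\cN(t)=c_0t^{\frac d2}+c_1t^{\frac{d-1}2}+O\big(t^{\frac{d-1}2}e^{-c\sqrt{\log t}}\big)\quad\text{as }t\to+\infty,
\end{equation}
where $c_0$ and $c_1$ are computed for that medium.

Our first result concerns homogeneous scatterers.

\begin{theorem}\label{thm1}
Let $d\ge2$, let $n\neq1$ be a positive constant, and let $\mathbf n$ be a smooth vector field equal to $\nu$ on $\Gamma$. Put $\Phi(x)=e^{q_0(x)/2}\big(x+q_1(x)\mathbf n(x)\big)$. If $\kappa$ is small enough, then almost surely the medium $(I,n,1)$ on the smooth domain $D=\Phi(\Omega)$ satisfies the two-term law.
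\end{theorem}

The second one concerns a fixed domain.

\begin{theorem}\label{thm2}
Let $d\ge3$ and assume \eqref{sign}. If $\kappa$ is small enough, then almost surely the medium $(A,e^{q_0+q_1}\Sigma_1,e^{q_0}\Sigma_2)$ on $\Omega$ satisfies the two-term law.
\end{theorem}

For instance, in $\R^3$, Theorem \ref{thm1} gives
\[
\cN(t)=\frac{(1+n^{3/2})|D|}{6\pi^2}\,t^{3/2}-\frac{(1+n)|\partial D|}{8\pi}\,t+o(t).
\]

The proofs also yield a bound on the resolvent very close to the eigenvalues.

\begin{theorem}\label{thm3}
Let $d\ge2$ and consider either of the two random media above, with $\kappa$ small. Almost surely, for every $k\ge1$ there is $C$ such that
\[
\|T(\lambda)\|\le\exp\big(C\log^2|\lambda|\big)\quad\text{whenever }|\lambda|\ge C\text{ and }\inf_j|\lambda-\lambda_j|\ge|\lambda|^{-k}.
\]
\end{theorem}

\begin{remark}
Letting $\kappa\to0$, we see that \eqref{law} holds for a $C^\infty$-dense set of domains, and of coefficients if $d\ge3$. We do not prove it for any particular medium, and we do not know whether Theorem \ref{thm2} holds for $d=2$.
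\end{remark}

\begin{remark}
The same proof, without Section \ref{sec-res}, gives Weyl's two-term formula for the Dirichlet Laplacian on $D$ with the remainder in \eqref{law}. This remainder gains more than any power of $\log t$. For comparison, Canzani and Galkowski \cite{CG} obtained a logarithmic gain for predominant metrics on closed manifolds.
\end{remark}

Let us describe the approach. Put $t=h^{-2}$ and choose a level of the series \eqref{series} whose cells have a small size $\rho\gg h$. Changing one random variable of this level changes a regularized version of $\cN(t)-c_0t^{d/2}$ by at most $(\rho/h)^{d-1}$, up to small losses. This is governed by the area of the cell and not by its volume. Summing the squares over the cells shows that the fluctuations are $o(h^{1-d})$. On the other hand, adding the same small constant to all these variables hardly changes their law, and it dilates the spectrum. Hence $\cN(t)-c_0t^{d/2}$ is close to its average over dilations, which a parametrix can compute. The regularization is harmless provided that the resolvent is not too large. We prove this by observing that, because the problem is complex symmetric, the Hessian of the logarithm of a determinant with respect to the medium is essentially the \emph{square} of a Green function.

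Several ingredients come from elsewhere. Rank inequalities and bounded differences for regularized determinants are standard in random matrix theory \cite{BC}. Hager and Sj\"ostrand \cite{HS} used random perturbations to prove one-term Weyl laws for non-selfadjoint operators, and Sj\"ostrand \cite{Sj} exploited complex symmetry for this purpose. Our finite matrix is a Schur complement, as in \cite{SZ}. The comparison with the Dirichlet problems through a boundary operator follows \cite{PV}.

Section \ref{sec-not} fixes the notations. In Section \ref{sec-mat} we reduce the problem to a finite matrix that depends locally on the medium. Theorem \ref{thm3} is proved in Section \ref{sec-res}. Section \ref{sec-smooth} treats the smoothed counting function, and Theorems \ref{thm1} and \ref{thm2} are proved in Section \ref{sec-weyl}.

\section{Notations}\label{sec-not}

In Theorem \ref{thm1} we pull the problem back to $\Omega$. This gives the medium
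\[
A=(\det D\Phi)\,D\Phi^{-1}D\Phi^{-T},\qquad \Sigma_1=n\det D\Phi,\qquad\Sigma_2=\det D\Phi,
\]
with the same eigenvalues, multiplicities, $c_0$ and $c_1$. In both theorems we thus have a random medium on $\Omega$, from now on denoted by $(A,\Sigma_1,\Sigma_2)$. Its realizations form a set $\cK$ that is bounded in $C^\infty(\bar\Omega)$. They are $O(\kappa)$-close in $C^2$ to the medium with $\kappa=0$. Constants are uniform on $\cK$. We write
\[
L=\dive(A\nabla\,\cdot),\quad m=\Sigma_1-\Sigma_2,\quad\cS=\operatorname{diag}(\Sigma_1,\Sigma_2),\quad\psi_{j,a}=\psi(2^j\cdot-a),\quad\sigma_j=\kappa2^{-j^2},
\]
and $\cS^0$ for the value of $\cS$ when $\kappa=0$.

The parameter $h>0$ is always small, $z=h^2\lambda$, $z_j=h^2\lambda_j$, and $\D_r=\{|z|<r\}$. Transposes refer to bilinear pairings. For a square matrix $\bM$ we set
\[
\tau=|\log h|^3,\qquad\cD(\bM)=\tfrac12\log\det\big(\bM^*\bM+e^{-2\tau}\big).
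\]

For a smooth domain $O\subset\Omega$, let $\cN_O$ count the Dirichlet eigenvalues of both operators $-\Sigma_\ell^{-1}L$ in $O$, and let $c_0^O$ be given by the formula for $c_0$ with $O$ in place of $\Omega$. We use the sharp one-term Weyl law of Seeley \cite{Se80}, see also \cite[Section 17.5]{Ho}. Its constant is uniform when the domain and the coefficients range over bounded subsets of $C^\infty$ with uniform ellipticity. By scaling, if $\rho\le1$ and a translate of $\rho^{-1}O$ belongs to a bounded family of smooth domains, then
\begin{equation}\label{seeley}
|\cN_O(t)-c_0^Ot^{d/2}|\le C(1+\rho^2t)^{\frac{d-1}2}\quad\text{for }t\ge0 .
\end{equation}

\section{A finite-dimensional reduction of the transmission eigenvalue problem}\label{sec-mat}

In this section Sobolev norms are semiclassical, that is, defined with $h\nabla$. Let $Y=H^2_0(\Omega)\times L^2(\Omega)$, $Y'=L^2(\Omega)\times H^{-2}(\Omega)$, and
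\[
\cL(z):Y\to Y',\qquad\cL(z)(w,v)=\big((h^2L+z\Sigma_1)w+mv,\ (h^2L+z\Sigma_2)v\big).
\]
Up to a rescaling of $v$, this is \eqref{pencil}. For an open set $O\subset\Omega$, let $\cL_O(z):[H^1_0(O)]^2\to[H^{-1}(O)]^2$ be given by the same expression. It is triangular, so its eigenvalues are those of the two Dirichlet problems in $O$, multiplied by $h^2$.

The main result of this section is the following.

\begin{proposition}\label{prop-mat}
If $\kappa$ is small, there are matrices $\bM(z)$ and $\bM_O(z)$ of size $N\le Ch^{-d}$, holomorphic and uniformly bounded in $\D_4$ and equal to $I$ at $z=-1$, with the following properties.
\begin{enumerate}
\item The zeros of $\det\bM$ are the $z_j\in\D_4$, with their multiplicities, and $1+\|\bM^{-1}\|$ is comparable to $1+\|\cL^{-1}\|$. The same holds for $\bM_O$ and $\cL_O$.
\item $|\cD(\bM)-\cD(\bM_\Omega)|\le C\tau^2h^{1-d}$.
\item Suppose that two media of $\cK$ coincide outside $B(x_0,\rho)$, where $h^{1/2}\le\rho\le1$, and that $O\supset\Omega\cap B(x_0,3\rho)$. With primes referring to the second medium,
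\[
\big|\cD(\bM)-\cD(\bM')-\cD(\bM_O)+\cD(\bM_O')\big|\le C\tau^2(\rho/h)^{d-1}.
\]
\end{enumerate}
\end{proposition}

\subsection{The problem at $z=-1$}
The next lemma is a uniform version of estimates of Sylvester \cite{Sy} and Kirsch \cite{Ki}.

\begin{lemma}\label{lem-base}
$\cL(-1):Y\to Y'$ is invertible, with a uniformly bounded inverse.
\end{lemma}

\begin{proof}
Let $H_\ell=\Sigma_\ell-h^2L$, so that $H_1=H_2+m$, and suppose that $-H_1w+mv=f$ and $-H_2v=g$. The substitution $(w,v)\mapsto(-w,v-w)$ exchanges the two indices and replaces $(f,g)$ by $(-f,g-f)$. We may therefore assume that $m<0$ near $\Gamma$. Testing the second equation with $w$, and the first with $v$ and with $w$, we get
\[
\langle H_1w,w\rangle-\int_\Omega m|v|^2=\Re\big(\langle g,w\rangle-\langle f,v+w\rangle\big).
\]
Choose $\chi\in C_c^\infty(\Omega)$ with $m\le-c<0$ on $\{\chi\ne1\}$. Test the second equation with $\chi\varphi$, where $\varphi\in H^2\cap H^1_0$ solves $H_2\varphi=\chi v$. This gives $\|\chi v\|_{L^2}\le C\|g\|_{H^{-2}}+Ch\|v\|_{L^2}$. Finally $\|w\|_{H^2}\le C(\|v\|_{L^2}+\|f\|_{L^2})$ by the first equation. These three relations yield $\|(w,v)\|_Y\le C\|(f,g)\|_{Y'}$.

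If $(v_*,w_*)\in L^2\times H^2_0$ annihilates the range, then $H_1v_*=0$ and $H_2w_*=mv_*$. Hence $(w_*,v_*+w_*)$ is in the kernel, and so it vanishes.
\end{proof}

\subsection{Proof of Proposition \ref{prop-mat}}
\emph{Step 1: construction.} Consider the cubes $Q_b$ of a grid of side $\eps h$ that meet $\Omega$. Let $J:[L^2(\Omega)]^2\to\C^N$ record the numbers $|Q_b|^{-1/2}\int_{Q_b}u$ for both components of $u$, functions being extended by zero. By Poincar\'e's inequality and duality, $I-J^*J$ has norm $O(\eps)$ from $H^1_0$ to $L^2$ and from $L^2$ to $H^{-1}$. Put
\[
\cU(z)=(z+1)\cS^0J^*,\qquad\cA(z)=\cL(z)-\cU(z)J .
\]
Then $\cA(z)=\cL(-1)+(z+1)\big(\cS-\cS^0+\cS^0(I-J^*J)\big)$. We fix $\eps$ and $\kappa$ so small that, by Lemma \ref{lem-base}, $\cA(z)$ has a uniformly bounded inverse for $z\in\D_4$. Define
\[
\bM=I+J\cA^{-1}\cU .
\]
We define $\bM_O$ in the same way from $\cL_O$, with the same cubes. Here the uniform invertibility of $\cL_O(-1)$ follows from the Lax--Milgram theorem. Assertion (1) follows from the factorization $\cL=\cA(I+\cA^{-1}\cU J)$, which preserves multiplicities \cite{GS}, and from
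\[
\bM^{-1}=I-J\cL^{-1}\cU,\qquad\cL^{-1}=\cA^{-1}-\cA^{-1}\cU\bM^{-1}J\cA^{-1}.
\]

\emph{Step 2: locality.} Let $e_b$ be a basis vector attached to $Q_b$, let $x_b$ be the center of $Q_b$, and let $u=\cA^{-1}\cU e_b$. We use the argument of Combes and Thomas. Conjugating by $e^\varphi$, with $\varphi=c\,(1+|x-x_b|^2/h^2)^{1/2}$, changes $\cA$ by $O(c)$ in norm. Hence $\|e^\varphi u\|_Y\le C$ for a small fixed $c>0$, and likewise for the Dirichlet problems. In particular, the entries of our matrices satisfy
\begin{equation}\label{decay}
|\bM_{ab}|\le Ce^{-c|x_a-x_b|/h}.
\end{equation}

Let $r=C_1\tau h$ with $C_1$ large. Consider two of our problems, of transmission or Dirichlet type, with operators $\cA$ and $\cA'$, whose coefficients coincide in $B(x_b,r)$. Assume either that they have the same domain and boundary conditions, or that $B(x_b,r)$ lies inside both domains. If they are of different types, let $\cA$ be the Dirichlet one. Take $\chi\in C_c^\infty(B(x_b,r))$ equal to $1$ on $B(x_b,r/2)$. By interior regularity, $\chi u$ is in the domain of $\cA'$, and
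\[
\cA'(\chi u)=\cU e_b+[\cA,\chi]u .
\]
Both $[\cA,\chi]u$ and $(1-\chi)u$ are $O(e^{-cr/(4h)})$. Therefore
\begin{equation}\label{local}
\text{the columns of index $b$ of the two matrices differ by at most }e^{-2\tau}.
\end{equation}
By \eqref{decay}, entries with $|x_a-x_b|\ge r$ are also at most $e^{-2\tau}$.

\emph{Step 3: conclusion.} On bounded matrices of size $O(h^{-d})$, the function $\cD$ has three properties. It is additive on direct sums. It changes by $O(1)$ if each entry changes by $O(e^{-2\tau})$. By the interlacing of singular values, it changes by $O(k\tau)$ if $k$ rows and the corresponding columns are deleted.

To prove (2), delete the $O(\tau h^{1-d})$ indices with $\dist(x_b,\Gamma)\le r$ and use \eqref{local}.

To prove (3), delete the indices for which $x_b$ is within $r$ of $\partial B(x_0,2\rho)$, and those for which $x_b\in B(x_0,2\rho)$ is within $r$ of $\Gamma$. There are $O(\tau(\rho/h)^{d-1})$ of them. Up to entries of size $e^{-2\tau}$, each of the four matrices then splits into a block inside $B(x_0,2\rho)$ and a block outside. By \eqref{local}, up to the same error, the outer blocks do not depend on the medium, and the inner blocks are the same for $\bM$ and $\bM_O$, and for $\bM'$ and $\bM_O'$. All the blocks cancel, which proves (3). \qed

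\subsection{The determinant}
Let $F(z)=\log|\det\bM(z)|$. This function is subharmonic and at most $Ch^{-d}$ in $\D_4$, and $F(-1)=0$. The Poisson--Jensen formula and Cramer's rule give
\begin{equation}\label{apriori}
\|F\|_{L^2(\D_3)}\le Ch^{-d},\qquad\log\|\bM^{-1}\|\le Ch^{-d}+|F|,\qquad\cN(t)\le C(1+t)^{d/2}.
\end{equation}
We call a medium \emph{$h$-regular} if $\|\bM(z)^{-1}\|\le e^{\tau/2}$ for $z\in\D_3$ outside a set of area $h^{2d+24}$. Outside that set $0\le\cD(\bM)-F\le Ne^{-\tau}$, and on it we can use \eqref{apriori} and $|\cD(\bM)|\le C\tau h^{-d}$. Thus $\int_{\D_3}|\cD(\bM)-F|\le h^{10}$. Since $\Delta F=2\pi\sum\delta_{z_j}$, every $h$-regular medium satisfies
\begin{equation}\label{girko}
\sum_j\phi(z_j)=\frac1{2\pi}\int\cD(\bM(z))\Delta\phi(z)+O(1)\quad\text{if }\phi\in C_c^\infty(\D_3),\ |\Delta\phi|\le h^{-5}.
\end{equation}
Here and below, integrals over $\C$ are with respect to area. The analogue of \eqref{girko} for $\bM_O$ holds for every medium, because $\|\cL_O(z)^{-1}\|\le C|\Im z|^{-2}$.

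\section{The resolvent of a random medium - Proof of Theorem \ref{thm3}}\label{sec-res}

The goal of this section is to prove

\begin{proposition}\label{prop-res}
For every $k\ge1$ there is $C_k$ such that, for small $h$, the expected area of
\[
\big\{z\in\D_3:\|\bM(z)^{-1}\|>\exp(C_k|\log h|^2)\big\}
\]
is at most $h^k$. In particular, the medium is $h$-regular with probability at least $1-h^4$.
\end{proposition}

We fix $k$ and $z\in\D_3$ with $|\Im z|\ge h^{k+1}$. In this section Sobolev norms are the usual ones. The letter $\Theta$ stands for a power of $h^{-1}$ whose exponent depends only on $d$ and $k$ and may change from line to line.

\subsection{The boundary operator}
Let $P_\ell$ be the Poisson operator of $L+\lambda\Sigma_\ell$ and let $\Lambda_\ell$ be its Dirichlet-to-Neumann map. The Dirichlet resolvents and the $P_\ell$ have norm at most $\Theta$ between the Sobolev spaces used below. By Green's formula,
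\[
B:=P_2^TmP_1=\lambda^{-1}(\Lambda_2-\Lambda_1):H^{-1/2}(\Gamma)\to H^{1/2}(\Gamma),\qquad B^T=B .
\]
Put $R=1+\|B^{-1}\|\in[1,+\infty]$ and $s=d+2$.

\begin{lemma}\label{lem-B}
\begin{enumerate}
\item Each of $R$ and $1+\|\bM(z)^{-1}\|$ is at most $\Theta$ times the other.
\item $\|Bg\|\ge c\|g\|$ on a subspace of codimension at most $\Theta$.
\item If $R<\infty$, there is an operator $K=K^T$ with $\|B^{-1}-K\|_{H^{1/2}\to H^{-1/2}}\le\Theta$ and the following property. As operators from $H^{-s}$ to $H^s$, $K$ has trace norm at most $\Theta R$, while $BK$ and $KB$ have trace norm at most $\Theta$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $g_0\in H^{-2}$, the $L^2$ solutions of $(L+\lambda\Sigma_2)v=g_0$ are $v_0+P_2g$ with $g\in H^{-1/2}(\Gamma)$, where $v_0$ is a particular solution of norm at most $\Theta\|g_0\|$. The equation $(L+\lambda\Sigma_1)w=f-mv$ is solvable in $H^2_0$ if and only if $P_1^T(f-mv)=0$, that is, $Bg=P_1^T(f-mv_0)$. The operators $P_\ell^T:L^2\to H^{1/2}$ have right inverses of norm at most $\Theta$. Together with Proposition \ref{prop-mat}, this gives (1).

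Let $P_0$ be the Poisson operator of $L$. Then $P_0^TP_0$ is a positive elliptic pseudodifferential operator of order $-1$, and $P_0^TmP_0-m|_\Gamma P_0^TP_0$ has order $-2$. Moreover $P_\ell-P_0$ gains two more derivatives than $P_0$, with norm at most $\Theta$. So, with $W_0=(m|_\Gamma P_0^TP_0)^{-1}$, the operators $I-W_0B$ and $I-BW_0$ gain one derivative, with norm at most $\Theta$. This implies (2), by restricting to high frequencies.

Let $S=(I-W_0B)^{s+d}$, and write $S=I-WB$ with $W=\sum_{i<s+d}(I-W_0B)^iW_0$. Then $B^{-1}=W+SB^{-1}$ and, by transposition, $B^{-1}=W^T+B^{-1}S^T$. Hence
\[
B^{-1}=W+SW^T+K,\qquad K:=SB^{-1}S^T,\qquad BK=(I-BW_0)^{s+d}S^T .
\]
Since the embedding $H^{s+d-1/2}(\Gamma)\subset H^s(\Gamma)$ is of trace class, (3) follows.
\end{proof}

\subsection{Variation of the medium}
For a smooth function $b$, let $B(t)$ be the boundary operator obtained when $q_1$ is replaced by $q_1+tb$, and let $\dot B_b=B'(0)$. This derivative is linear in $b$.

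\begin{lemma}\label{lem-hess}
There are a constant $C_0$ and a level $j_1$, with $2^{j_1}$ comparable to a fixed power of $h^{-1}$, such that the following holds. If $h^{-C_0}\le R<\infty$, then
\[
|\tr(\dot B_bK\dot B_bK)|\ge h^{C_0}R^2
\]
for some $b$ that is either one of the $\psi_{j_1,a}$ or a sum of two distinct ones.
\end{lemma}

\begin{proof}
Let $x\in\Gamma$ and $j\ge1$, and choose $b=\psi_{j,a}$ with $b(x)\ge c$. We claim that
\begin{equation}\label{var}
\dot B_b=\gamma_b\,\delta_x\otimes\delta_x+E+E_1B+BE_2,
\end{equation}
where $c2^{-jd}\le|\gamma_b|\le C$ and, as operators from $H^s$ to $H^{-s}$, $\|E\|\le\Theta2^{-j}|\gamma_b|$ and $\|E_1\|+\|E_2\|\le\Theta$. The exponents do not depend on $j$.

Write $u_\ell=P_\ell g$ and $u_\ell'=P_\ell g'$. In the setting of Theorem \ref{thm2},
\[
\langle\dot B_bg,g'\rangle=\int_\Omega b\,\Sigma_1u_1u_1' .
\]
Since $\|u_1\|_{C^1}\le\Theta\|g\|_{H^s}$, we get \eqref{var} with $\gamma_b=\int_\Omega b\Sigma_1$ and $E_1=E_2=0$.

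In the setting of Theorem \ref{thm1}, we compute in $D$, whose boundary moves with velocity $V=(be^{q_0/2}\mathbf n)\circ\Phi^{-1}$. With $\Sigma_1=n$ and $\Sigma_2=1$, Hadamard's formula reads
\[
\langle\dot\Lambda_\ell g,g'\rangle=\int_{\partial D}(\nabla u_\ell\cdot\nabla u_\ell'-\lambda\Sigma_\ell u_\ell u_\ell')\,V\cdot\nu-\partial_\nu u_\ell\,V\cdot\nabla u_\ell'-\partial_\nu u_\ell'\,V\cdot\nabla u_\ell .
\]
The functions $u_1$ and $u_2$ agree on $\partial D$, and their normal derivatives differ by $\lambda Bg$, up to the surface Jacobian of $\Phi$. Subtracting the two formulas, we find that $\langle\dot B_bg,g'\rangle$ is $(n-1)\int_{\partial D}u_1u_1'\,V\cdot\nu$ plus terms that contain $Bg$ or $Bg'$ as a factor. For small $\kappa$, $V\cdot\nu$ is comparable to $b\circ\Phi^{-1}$. So \eqref{var} holds with $\gamma_b=(n-1)\int_{\partial D}V\cdot\nu$.

By Lemma \ref{lem-B}, $K$ has a continuous symmetric kernel, and $\sup|K(x,y)|\ge cR-\Theta$. Choose $x,y\in\Gamma$ where the supremum is attained, and corresponding functions $b,b'$. We insert \eqref{var} in the trace. Whenever $E_1B$ or $BE_2$ occurs, $B$ stands next to $K$ up to a cyclic permutation, and one factor $R$ is saved. Thus, if $\Theta2^{-j}\le1$,
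\[
\tr(\dot B_bK\dot B_{b'}K)=\gamma_b\gamma_{b'}\big(K(x,y)^2+O(\Theta2^{-j}R^2)\big)+O(\Theta R).
\]
Take $j=j_1$ with $2^{-j_1}$ comparable to such a high power of $h$ that $\Theta2^{-j_1}=o(1)$. If $R$ exceeds a large enough power of $h^{-1}$, the right-hand side has modulus at least $c2^{-2dj_1}R^2$. The lemma follows by polarization.
\end{proof}

\subsection{Proof of Proposition \ref{prop-res}}
From now on $\Theta$ also absorbs powers of $2^{j_1}$. Call a medium \emph{admissible} for $z$ if $\log R\le h^{-d-k-2}$. Let $b$ be one of the at most $\Theta$ functions of Lemma \ref{lem-hess} whose support meets $\bar\Omega$. We claim that, for $0<\eps'<1$,
\begin{equation}\label{claim}
\mathbb P\Big(\text{the medium is admissible and }|\tr(\dot B_bK\dot B_bK)|>\Theta(\eps'^{-2}+R)\Big)\le\Theta\,\eps'/\sigma_{j_1}.
\end{equation}

Assume this for the moment, and take $\eps'=\sigma_{j_1}h^C$ with $C$ large. Outside an event of probability $h^{k+1}$, Lemma \ref{lem-hess} shows that an admissible medium satisfies $R^2\le\Theta(\eps'^{-2}+R)$. Since $j_1=O(|\log h|)$, this gives $R\le\exp(C|\log h|^2)$. By \eqref{apriori} and Lemma \ref{lem-B}, every medium is admissible for all $z$ outside a set of area $O(h^{k+1})$. Integrating in $z$ gives the first assertion of the proposition, and Markov's inequality gives the second.

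We now prove \eqref{claim}. Replacing $q_1$ by $q_1+tb$ shifts one or two of the variables $\zeta_{1,j_1,a}$ by $t/\sigma_{j_1}$. By Fubini's theorem it suffices to show that, on each line in this direction, the event in \eqref{claim} has $t$-length at most $\Theta\eps'$. We may assume that the line contains an admissible medium, and we take it as the origin $t=0$. Only $|t|\le2\sigma_{j_1}$ matters.

By Lemma \ref{lem-B}(2) and the singular value decomposition, there is a bounded operator $Z$ of rank at most $\Theta$ with $\|(B(0)+Z)^{-1}\|\le C$. The coefficients depend holomorphically on $t$. By Neumann series, $B(t)$ is holomorphic and $B_\circ(t)=B(t)+Z$ has a bounded inverse in a complex disc $|t|\le t_1=1/\Theta$. Note that $2\sigma_{j_1}<t_1/4$ for small $h$. The function
\[
e(t)=\det\big(I-ZB_\circ(t)^{-1}\big)
\]
satisfies $\log|e|\le\Theta$ in this disc. Also $e(0)^{-1}=\det(I+ZB(0)^{-1})$, so that $\log|e(0)|\ge-\Theta$ by admissibility. By the Poisson--Jensen formula, $e$ has at most $\Theta$ zeros in $|t|\le t_1/2$, and
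\[
|(\log e)''(t)|\le\Theta\,\eps'^{-2}
\]
if $|t|\le t_1/4$ and $t$ is at distance at least $\eps'$ from these zeros. This excludes a set of real $t$ of length at most $\Theta\eps'$.

At a remaining real $t$, let $G=B^{-1}-B_\circ^{-1}$. It has rank at most $\Theta$ and norm at most $CR$. We have
\[
(\log e)'=\tr(\dot B_bG),\qquad G'=-G\dot B_bG-G\dot B_bB_\circ^{-1}-B_\circ^{-1}\dot B_bG .
\]
Therefore $(\log e)''=-\tr(\dot B_bG\dot B_bG)+O(\Theta R)$. Since $\|G-K\|\le\Theta$ and $G+K$ has trace norm at most $\Theta R$, we may replace $G$ by $K$ in this formula. This proves \eqref{claim}. \qed

\subsection{Proof of Theorem \ref{thm3}}
Apply Proposition \ref{prop-res} with a large $k'$. By Markov's inequality and the Borel--Cantelli lemma, almost surely the set in that proposition has area at most $h^{k'-4}$ whenever $h^{-2}$ is a large integer. Given $\lambda$ as in the theorem, let $h^{-2}$ be the integer part of $|\lambda|$. The function $\log\|\bM^{-1}\|$ is subharmonic in the disc of center $h^2\lambda$ and radius $h^{2k+3}$. By \eqref{apriori}, its mean over this disc is at most
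\[
C_{k'}|\log h|^2+Ch^{-4k-6}h^{(k'-4)/2}h^{-d}.
\]
For $k'$ large this is $O(|\log h|^2)$. We conclude by Proposition \ref{prop-mat}(1). \qed

\section{The smoothed counting function}\label{sec-smooth}

This section is deterministic. Put $\cW_h(s)=c_0h^{-d}s^{d/2}+c_1h^{1-d}s^{(d-1)/2}$ for $s\ge0$. For $\phi\in C_c^\infty((-2,2))$ and an integer $n_0$, define the almost analytic extension
\[
\tilde\phi(x+iy)=\chi_0(y)\sum_{j=0}^{n_0}\phi^{(j)}(x)\frac{(iy)^j}{j!},
\]
where $\chi_0\in C_c^\infty((-1,1))$ is fixed and equals $1$ near $0$.

\begin{proposition}\label{prop-smooth}
There are $\eps_0\in(0,1)$ and $n_0\ge2$, depending only on $d$, such that for small $h$ every $z_j\in\D_3$ is within $h^{\eps_0}$ of $[0,\infty)$, and
\[
\Big|\sum_j\tilde\phi(z_j)-\int_0^\infty\phi\,d\cW_h\Big|\le Ch^{\frac32-d}\|\phi\|_{C^{n_0+1}} .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a trace identity.} Let $T_\Omega(\lambda)$ be the solution operator of \eqref{pencil} with Dirichlet conditions on $w$ and $v$, and let $z_j^\Omega$ be its eigenvalue parameters multiplied by $h^2$. Let $\cE g$ be the solution of the homogeneous system with $w=0$ and $v=g$ on $\Gamma$, and let $\partial_A(w,v)=A\nabla w\cdot\nu|_\Gamma$. Green's formula gives $\partial_A\cE=-B$, and differentiation of the system gives $\partial_\lambda\cE=-T_\Omega\cE$. Hence
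\[
T-T_\Omega=\cE B^{-1}\partial_AT_\Omega,\qquad\partial_\lambda B=\partial_AT_\Omega\cE .
\]
In particular, $\lambda\notin[0,\infty)$ is not an eigenvalue if $B$ is invertible. Each derivative in $\lambda$ gains two orders. After $d$ derivatives, all the terms in Leibniz's formula are thus of trace class. Lidskii's theorem and the cyclicity of the trace give
\begin{equation}\label{traceid}
\sum_j\partial_z^d\frac1{z-z_j}=\sum_j\partial_z^d\frac1{z-z_j^\Omega}+\tr\partial_z^d\big(B^{-1}\partial_zB\big).
\end{equation}

\emph{Step 2: the parametrix.} Let $z\in\D_3$ and $\theta=\dist(z,[0,\infty))>0$. For $(x,\xi)\in T^*\Gamma$ put
\[
a=A\nu\cdot\nu,\qquad Q=A\xi\cdot\xi-\frac{(A\xi\cdot\nu)^2}a,\qquad r_\ell=\sqrt{\frac{Q-z\Sigma_\ell}a},
\]
so that $\Re r_\ell\ge c\theta(1+|\xi|)$. We use the standard parameter-dependent parametrix for the Dirichlet problem \cite{Se69,Gr}; see also \cite{PV,V18} for its use as $\theta\to0$. At distance $y$ from $\Gamma$, the leading symbol of $P_\ell$ is $e^{-(r_\ell+ir_0)y/h}$, where $r_0$ is real, odd in $\xi$ and independent of $\ell$. The subsequent terms are obtained by differentiations, algebraic operations and divisions by $r_\ell$. The final error is removed with the Dirichlet resolvent, whose norm is $O(\theta^{-1})$. Every symbol seminorm and every constant in a remainder is therefore bounded by a power of $\theta^{-1}$. Only finitely many of them are needed. So there is $N_0=N_0(d)$ such that the following two facts hold when $h\theta^{-N_0}$ is small.

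First, the classical two-term expansion of the Dirichlet trace holds with this dependence on $\theta$:
\begin{multline*}
\sum_j\partial_z^d\frac1{z-z^\Omega_j}=\sum_{\ell=1}^2\bigg(\frac1{(2\pi h)^d}\int_{T^*\Omega}\partial_z^d\frac1{z-A\xi\cdot\xi/\Sigma_\ell}\\
-\frac1{4(2\pi h)^{d-1}}\int_{T^*\Gamma}\partial_z^d\frac1{z-Q/\Sigma_\ell}\bigg)+O(h^{2-d}\theta^{-N_0}).
\end{multline*}

Second, integrating in $y$ in the formula $B=P_2^TmP_1$, we see that $h^{-1}B$ is a semiclassical pseudodifferential operator of order $-1$ with principal symbol $m/(r_1+r_2)$. Each derivative in $z$ lowers its order by two. By \eqref{sign} it is elliptic. So $B$ is invertible, and
\[
\tr\partial_z^d(B^{-1}\partial_zB)=-\frac1{(2\pi h)^{d-1}}\int_{T^*\Gamma}\partial_z^{d+1}\log(r_1+r_2)+O(h^{2-d}\theta^{-N_0}).
\]

The elementary identity
\[
\log\frac{r_1+r_2}2=\frac1\pi\int_0^{\pi/2}\log(r_1^2\cos^2\alpha+r_2^2\sin^2\alpha)\,d\alpha
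\]
holds for $z<0$, and then off $[0,\infty)$ by continuation. It gives
\[
\partial_z\log(r_1+r_2)=\frac1\pi\int_0^{\pi/2}\frac{d\alpha}{z-Q/(\Sigma_1\cos^2\alpha+\Sigma_2\sin^2\alpha)} .
\]
Moreover $|\{\xi\in T_x^*\Gamma:Q<s\}|=\omega_{d-1}s^{(d-1)/2}\sqrt{a/\det A}$. Let $\eps_0=1/(4N_0)$. We conclude that there is no eigenvalue in $\D_3$ with $\theta\ge h^{2\eps_0}$, and that \eqref{traceid} becomes
\begin{equation}\label{traceasy}
\sum_j\partial_z^d\frac1{z-z_j}-\int_0^\infty\partial_z^d\frac1{z-s}\,d\cW_h(s)=O(h^{\frac32-d})\qquad\text{for }\theta\ge h^{2\eps_0}.
\end{equation}

\emph{Step 3: conclusion.} The kernel
\[
e(z,\mu)=\frac{(z+1)^d}{(\mu+1)^d(z-\mu)}
\]
differs from $(z-\mu)^{-1}$ by a polynomial in $z$ of degree less than $d$, and it vanishes to order $d$ at $z=-1$. Set
\[
Z(z)=\sum_je(z,z_j)-\int_0^\infty e(z,s)\,d\cW_h(s).
\]
Integrating \eqref{traceasy} $d$ times along the segment from $-1$ to $z$, we get $Z(z)=O(h^{3/2-d})$ for $\theta\ge h^{\eps_0}$. Also $\int_{\D_3}|Z|\le Ch^{-d}$ by the bound on $\cN$ in \eqref{apriori}. The Cauchy--Pompeiu formula gives
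\[
\sum_j\tilde\phi(z_j)-\int_0^\infty\phi\,d\cW_h=-\frac1\pi\int Z\,\bar\partial\tilde\phi .
\]
Since $|\bar\partial\tilde\phi|\le C|\Im z|^{n_0}\|\phi\|_{C^{n_0+1}}$, it suffices to choose $n_0\ge2/\eps_0$.
\end{proof}

\section{The two-term Weyl law - Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec-weyl}

\subsection{Parameters and test functions}
Fix $\eps_1>0$ with $\eps_1\le\eps_0/2$ and $\eps_1(n_0+1)\le1/4$. Let $j_0$ be the integer part of $\big(\frac{\eps_1}2\log_2(1/h)\big)^{1/2}$, and set
\[
\beta=h^{\eps_1},\qquad\rho=C_\psi2^{-j_0},\qquad\eta=\rho^{1/4}.
\]
The constant $C_\psi$ is chosen so that each $\psi_{j_0,a}$ whose support meets $\bar\Omega$ is supported in a ball of radius $\rho$ centered in $\bar\Omega$. Thus $\eta$ is larger than any positive power of $h$, and
\begin{equation}\label{param}
\tau^4\eta\le e^{-c\sqrt{|\log h|}},\qquad\rho^{-d}\beta/\sigma_{j_0}\to0\quad\text{as }h\to0 .
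\end{equation}

Write $z=e^{x+iy}$ and $\varpi(y)=(h^2+\sin^2(y/2))^{1/2}$. Let $\chi$ be smooth and non-increasing, with $\chi=1$ on $(-\infty,-1]$ and $\chi=0$ on $[1,\infty)$. Define
\[
\phi_\pm(z)=\chi\Big(\frac x{\eta\varpi(y)}\mp1\Big),\qquad\text{so that}\qquad\phi_-\le\mathbf 1_{\{|z|\le1\}}\le\phi_+ .
\]
The second derivatives of $\phi_\pm$ in $(x,y)$ are $O((\eta\varpi)^{-2})$ and vanish for $|x|>2\eta\varpi$. Hence
\begin{equation}\label{lap}
\int|\Delta\phi_\pm|\le C\eta^{-1}|\log h|,\qquad|\Delta\phi_\pm|\le h^{-3}.
\end{equation}
For a function $\phi$ on $\C$ put $\phi^s(z)=\phi(e^{-s}z)$ and
\[
\bar\phi=\int\phi^s\,\varrho(s/\beta)\frac{ds}\beta,
\]
where $\varrho\in C_c^\infty((-1,1))$ is non-negative with integral $1$. The functions $\phi_\pm^s$, $|s|\le\beta$, and $\bar\phi_\pm$ also satisfy \eqref{lap}, and they are non-increasing on $[0,\infty)$. We call them \emph{cutoffs}. Finally, set
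\[
X(\phi)=\sum_j\phi(z_j)-c_0h^{-d}\int_0^\infty\phi(u)\,d(u^{d/2}).
\]
Since $\varpi(0)=h$,
\begin{equation}\label{sandwich}
X(\phi_-)-C\eta h^{1-d}\le\cN(h^{-2})-c_0h^{-d}\le X(\phi_+)+C\eta h^{1-d}.
\end{equation}

\subsection{The averaged cutoffs}

\begin{lemma}\label{lem-avg}
Every $h$-regular medium satisfies $X(\bar\phi_\pm)=c_1h^{1-d}+O(\tau^2\eta h^{1-d})$.
\end{lemma}

\begin{proof}
We first show that most eigenvalues are very close to the real axis. Let $\chi_1\in C_c^\infty(\R)$ be non-negative and equal to $1$ on $[-2,2]$, and let
\[
\Psi(z)=\varpi(y)\chi_1(x/\beta)\chi_1(y/\beta).
\]
Then $\int|\Delta\Psi|\le C\beta$. By \eqref{girko} for $\bM$ and $\bM_\Omega$, Proposition \ref{prop-mat}(2), and \eqref{seeley},
\begin{equation}\label{imag}
\sum_j\Psi(z_j)\le\sum_j\Psi(z_j^\Omega)+C\beta\tau^2h^{1-d}\le C\beta\tau^2h^{1-d}.
\end{equation}
Here we used that the $z_j^\Omega$ are positive and that $\varpi(0)=h$.

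Let $\phi$ be the average of the dilates of $\mathbf 1_{\{|z|\le1\}}$, defined as above, and let $\tilde\phi$ be the almost analytic extension of $\phi|_\R$. Then $|\bar\phi_\pm-\phi|\le C\eta\varpi/\beta$. For $|\Im z|\le\beta$ we also have $|\phi-\Re\tilde\phi|\le C|\Im z|^2/\beta^2$. By Proposition \ref{prop-smooth}, the $z_j\in\D_3$ are within $h^{\eps_0}$ of $[0,\infty)$, and $h^{\eps_0}\le\beta^2$. So at $z_j$ both differences vanish unless $|x|\le2\beta$ and $|y|\le 2\beta$, and
\[
\sum_j|\bar\phi_\pm(z_j)-\Re\tilde\phi(z_j)|\le C\Big(\frac\eta\beta+\frac{h^{\eps_0}}{\beta^2}\Big)\sum_j\Psi(z_j)\le C\tau^2\eta h^{1-d}.
\]
Since $\|\phi|_\R\|_{C^{n_0+1}}\le Ch^{-1/4}$, Proposition \ref{prop-smooth} gives
\[
\sum_j\Re\tilde\phi(z_j)=c_0h^{-d}\int_0^\infty\phi\,d(u^{d/2})+c_1h^{1-d}+O\big((\beta+h^{1/4})h^{1-d}\big).
\]
Replacing $\phi$ by $\bar\phi_\pm$ changes the last integral by $O(\eta h)$. The lemma follows.
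\end{proof}

\subsection{Concentration}

\begin{proposition}\label{prop-conc}
With probability at least $1-Ch^4$, the medium is $h$-regular and
\[
|X(\phi_\pm)-X(\bar\phi_\pm)|\le C\tau^4\eta h^{1-d}.
\]
\end{proposition}

\begin{proof}
Let $\mathcal I$ be the set of $a$ such that the support of $\psi_{j_0,a}$ meets $\Gamma$ in the case of Theorem \ref{thm1}, and meets $\bar\Omega$ in the case of Theorem \ref{thm2}. Its cardinality is $O(\rho^{1-d})$ in the first case and $O(\rho^{-d})$ in the second. Since $d\ge2$ in the first case and $d\ge3$ in the second,
\begin{equation}\label{count}
|\mathcal I|^{1/2}\rho^{d-1}\le C\rho^{1/2}.
\end{equation}
We condition on all the random variables except $\zeta=(\zeta_{0,j_0,a})_{a\in\mathcal I}$. By Proposition \ref{prop-res}, outside an event of probability $10h^4$ the conditional probability of being $h$-regular is at least $9/10$. We assume this from now on. For a cutoff $\phi$ let
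\[
\hat X(\phi)=\frac1{2\pi}\int\cD(\bM(z))\Delta\phi(z)-c_0h^{-d}\int_0^\infty\phi\,d(u^{d/2}),
\]
and let $\mu(\phi)$ be its conditional expectation. By \eqref{girko}, $\hat X(\phi)=X(\phi)+O(1)$ for $h$-regular media.

\emph{Step 1: bounded differences.} Change one coordinate of $\zeta$. The medium changes only in a ball $B(x_0,\rho)$ with $x_0\in\bar\Omega$. Choose a smooth domain $O\subset\Omega$ that contains $\Omega\cap B(x_0,3\rho)$ and such that $\rho^{-1}(O-x_0)$ lies in a fixed bounded family of smooth domains. One can take a ball, or the image of a rounded half-ball under a boundary chart.

The changes of $c_0$ and of $c_0^O$ are equal. By Proposition \ref{prop-mat}(3) and \eqref{lap}, the change of $\hat X(\phi)$ is therefore equal, up to $O(\eta^{-1}\tau^3(\rho/h)^{d-1})$, to the change of
\[
\frac1{2\pi}\int\cD(\bM_O)\Delta\phi-c_0^Oh^{-d}\int_0^\infty\phi\,d(u^{d/2}).
\]
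By \eqref{girko} for $\bM_O$, this quantity is
\[
-\int_0^\infty\phi'(u)\big(\cN_O(uh^{-2})-c_0^O(uh^{-2})^{d/2}\big)\,du+O(1),
\]
which is $O((\rho/h)^{d-1})$ by \eqref{seeley}. So $\hat X(\phi)$ changes by at most $\Delta_h=C\eta^{-1}\tau^3(\rho/h)^{d-1}$.

McDiarmid's inequality \cite{McD} states that a function of $k$ independent variables, which changes by at most $\Delta_h$ when one variable changes, deviates from its mean by more than $E$ with probability at most $2\exp(-2E^2/(k\Delta_h^2))$. Take $E=\tau|\mathcal I|^{1/2}\Delta_h$. By \eqref{count}, $E\le C\tau^4\eta h^{1-d}$, and for each cutoff $\phi$,
\begin{equation}\label{mcd}
\mathbb P_\zeta\big(|\hat X(\phi)-\mu(\phi)|>E\big)\le2e^{-2\tau^2}.
\end{equation}

\emph{Step 2: invariance of the mean.} Let $|s|\le\beta$, and let $\zeta'$ be obtained by adding $s/\sigma_{j_0}$ to every coordinate of $\zeta$. Recall that $\sum_a\psi_{j_0,a}=1$. In Theorem \ref{thm2}, both $\Sigma_\ell$ are multiplied by $e^s$. In Theorem \ref{thm1}, $\Phi|_\Gamma$ is multiplied by $e^{s/2}$, so $D$ is replaced by $e^{s/2}D$. In both cases the eigenvalues are multiplied by $e^{-s}$ and $c_0$ by $e^{sd/2}$. Thus
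\begin{equation}\label{cov}
X_{\zeta'}(\phi_\pm)=X_\zeta(\phi_\pm^s).
\end{equation}
By \eqref{param}, $\zeta'$ stays in $[-1,1]^{\mathcal I}$ with probability $1-o(1)$. The translation preserves Lebesgue measure. In view of \eqref{mcd}, we can therefore find $\zeta$ such that $\zeta$ and $\zeta'$ both lie in this cube, both give $h$-regular media, and
\[
|\hat X_\zeta(\phi_\pm^s)-\mu(\phi^s_\pm)|\le E,\qquad|\hat X_{\zeta'}(\phi_\pm)-\mu(\phi_\pm)|\le E .
\]
With \eqref{cov}, this shows that $|\mu(\phi_\pm^s)-\mu(\phi_\pm)|\le2E+C$ for all $|s|\le\beta$. Averaging in $s$, we get
\[
|\mu(\bar\phi_\pm)-\mu(\phi_\pm)|\le2E+C .
\]
It remains to apply \eqref{mcd} to the four cutoffs $\phi_\pm$ and $\bar\phi_\pm$, and to use once more that the medium is $h$-regular with probability at least $1-h^4$.
\end{proof}

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}
Let $t=h^{-2}$ run over the integers. The probabilities $Ch^4=Ct^{-2}$ are summable. By the Borel--Cantelli lemma, almost surely the conclusion of Proposition \ref{prop-conc} holds for all large integers $t$. Lemma \ref{lem-avg}, \eqref{sandwich} and \eqref{param} then give
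\[
\cN(t)=c_0t^{\frac d2}+c_1t^{\frac{d-1}2}+O\big(t^{\frac{d-1}2}e^{-c\sqrt{\log t}}\big)
\]
for such $t$. Between two consecutive integers, $\cN$ is monotone and the two main terms vary by $O(t^{d/2-1})$. Hence \eqref{law} holds. \qed

\end{document}
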